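\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dive}{div}

\title{Rigidity of $C^2$ unstable bundles for contact Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the unstable bundle of a smooth contact Anosov flow is $C^2$, then it is $C^\infty$. There is no assumption on the dimension, on the expansion rates or on the stable bundle, and the exponent $2$ is optimal. For contact flows, this removes the dependence on the expansion rates from the rigidity theorems of Hasselblatt and of Guillarmou--de Poyferr\'e. Together with the theorem of Benoist--Foulon--Labourie, it proves the conjecture that a contact Anosov flow with $C^2$ splitting is algebraic up to finite covers and a smooth time change. The proof derives an overdetermined elliptic system for the second derivatives of the bundle.
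\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $M$ is a closed connected manifold of dimension $2n+1$ with a fixed Riemannian metric, $\alpha$ is a smooth contact form on $M$, and $X$ is its Reeb vector field. Smooth always means $C^\infty$. We assume that the flow $\varphi_t$ of $X$ is Anosov. Thus there are an invariant splitting
\[ TM=\R X\oplus E_u\oplus E_s \]
and constants $C,\nu>0$ for which
\begin{equation}\label{anosov}
\|d\varphi_{-t}|_{E_u}\|+\|d\varphi_t|_{E_s}\|\leq Ce^{-\nu t},\qquad t\geq 0.
\end{equation}
Such flows are called \emph{contact Anosov flows}. They include the geodesic flows of negatively curved Riemannian and Finsler metrics.

The bundles $E_u$ and $E_s$ are H\"older continuous, with an exponent close to $2$ when the expansion rates are tightly bunched \cite{Has94}. More regularity is a sign of rigidity. For $n=1$, Hurder--Katok \cite{HK90} proved that $C^2$ bundles are smooth, and Ghys \cite{Ghy87} classified the flows with smooth bundles. For $n\geq 2$ the classification is due to Benoist--Foulon--Labourie \cite{BFL92}, who indicate that it is enough for both bundles to be $C^k$, with $k$ large in terms of $n$. Hasselblatt \cite{Has92} showed that regularity above a threshold determined by the expansion rates implies smoothness. Sobolev results of this type were obtained by de la Llave \cite{Lla01} and, with paradifferential methods, by Guillarmou--de Poyferr\'e. By \cite[Theorem 2]{GdP21}, the unstable bundle of a volume preserving Anosov flow is smooth if it lies in $H^s$ with
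\begin{equation}\label{oldthreshold}
s>\frac{\nu_u^{\max}+\nu_s^{\max}}{\nu_s^{\min}},
\end{equation}
where $\nu_{u/s}^{\max/\min}$ are the extremal rates on $E_u$ and $E_s$. For a contact flow the right hand side equals $2\nu_u^{\max}/\nu_u^{\min}$, which exceeds $2$ unless all the rates coincide.

The statement that a $C^2$ splitting of a contact Anosov flow is smooth, in every dimension, is recorded in \cite{GdP21} as a folklore conjecture. For Riemannian geodesic flows in negative curvature, Hamenst\"adt \cite{Ham95} proved that a $C^2$ splitting forces the Liouville measure to have maximal entropy. That case therefore follows from Katok's entropy conjecture, a proof of which is given in the recent preprint \cite{OAI26} and uses the geometry at infinity of the universal cover. To our knowledge, the conjecture has remained open for general contact Anosov flows in each dimension $2n+1\geq 5$.

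We prove it here, in a stronger form that involves only one of the two bundles. \emph{For every contact Anosov flow} (see Theorem \ref{main}),
\[ E_u\in C^2\quad\Longrightarrow\quad E_u\in C^\infty. \]
This gives a Sobolev threshold that does not depend on the rates, and it extends the classification of \cite{BFL92} to $C^2$ splittings. The exponent $2$ cannot be lowered, and the contact assumption cannot be replaced by preservation of volume (Remark \ref{sharp}). We do not use the results of \cite{Ham95,OAI26}.

The idea is as follows. The denominator in \eqref{oldthreshold} comes from the slowest stable direction. In the \emph{fastest} stable direction the corresponding ratio is exactly $2$, because $d\alpha$ makes $E_u$ and $E_s$ dual. We first show that a $C^2$ unstable bundle is indeed smooth along a fast stable vector field through almost every point (Proposition \ref{fastexist}). Next, we move these vector fields by the unstable holonomy. They span an integrable distribution, and an obstruction of Godbillon--Vey type shows that it contains all the transverse directions (Propositions \ref{nofoliation} and \ref{spanning}). Finally, the transverse Hessian of $E_u$ is polynomial on each unstable leaf, modulo a smoother term (Proposition \ref{polynomial}). Each fast field gives a first order equation for the coefficients of this polynomial. Finitely many of these equations form an elliptic system, which gains almost one derivative, and the argument can be repeated.

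Several ingredients have earlier sources. The use of Bony's calculus \cite{Bon81} to bootstrap the regularity of $E_u$ comes from \cite{GdP21}. The affine structure on unstable leaves is the one used by Kanai \cite{Kan88}; see also \cite{GRH26}. Proposition \ref{nofoliation} combines Bott's vanishing argument \cite{Bot70} with integrations by parts of the kind used in \cite{BFL92,Ham95}, and its integrals are modelled on the Godbillon--Vey invariants of Foulon--Hasselblatt \cite{FoH17}. The study of $E_u$ along a single stable leaf is central in Tsujii--Zhang \cite{TZ23}. Lefeuvre--Potrie \cite{LP26} propagate regularity from an open piece of a leaf, whereas we start from a single direction in the leaf.

\section{Paradifferential and leafwise calculus}

\subsection{H\"older spaces and an elliptic estimate}

All function spaces are local. For $\sigma\geq 0$, $C^\sigma$ is the usual H\"older space, with its classical meaning when $\sigma$ is an integer. For $\sigma\in(-1,0)$ it is the Zygmund space, which consists of the distributions $g_0+\sum_j\pl_jg_j$ with $g_j\in C^{\sigma+1}$. For $\sigma\geq 0$ we set $C^{\sigma-}=\bigcap_{-1<\sigma'<\sigma}C^{\sigma'}$. Multiplication extends to a continuous map
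\begin{equation}\label{product}
C^\sigma\times C^{\sigma'}\to C^\sigma\qquad\text{if }\sigma\leq\sigma',\quad \sigma+\sigma'>0,
\end{equation}
see \cite{Bon81,Tay91}. A $C^r$ diffeomorphism with $r\geq 1$ preserves $C^\sigma$ for $0\leq\sigma\leq r$. If $r\geq 2$ it also preserves $C^\sigma$ for $-1<\sigma<0$, by the chain rule and \eqref{product}. The Leibniz and chain rules used below in negative regularity follow from the smooth case by mollification.

\begin{lemm}\label{interp}
Let $g(z,u)$ be a $C^r$ function of two groups of variables, with $r>0$. If $\pl_u^\beta g$ is locally bounded for all $\beta$, then $\pl_u^\beta g\in C^{r-}$ for all $\beta$.
\end{lemm}

\begin{proof}
We may assume that $g$ has compact support. Its Littlewood--Paley blocks satisfy $\|g_j\|_{L^\infty}\leq C2^{-jr}$ and $\|\pl_u^\gamma g_j\|_{L^\infty}\leq C_\gamma$ for all $\gamma$. The Landau--Kolmogorov inequality in $u$ gives $\|\pl_u^\beta g_j\|_{L^\infty}\leq C_l2^{-jr(1-|\beta|/l)}$ for every $l>|\beta|$.
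\end{proof}

The next lemma is a form of Bony's elliptic regularity theorem. We write $T_a$ for the paradifferential operator with symbol $a$.

\begin{lemm}\label{elliptic}
Let $\rho>0$ be a non-integer. Let $a_1,\dots,a_n$ be real rectangular matrices of class $C^\rho$ near $0\in\R^n$, such that $\sum_j\xi_ja_j(0)$ is injective for all $\xi\in\R^n\setminus\{0\}$. If
\[ \kappa\in C^0\cap C^{\rho-1},\qquad \sum_j\pl_j(a_j\kappa)\in C^{\rho-1},\]
then $\kappa\in C^\rho$ near $0$.
\end{lemm}

\begin{proof}
Replace $a_j$ by $a_j(0)+\chi(a_j-a_j(0))$, where $\chi$ is a cutoff with small support. Then the symbol $a(z,\xi)=i\sum_j\xi_ja_j(z)$ is injective, uniformly for $z\in\R^n$ and $|\xi|=1$. Multiply $\kappa$ by a cutoff supported where $\chi=1$. The hypotheses are preserved.

Since $\kappa$ is bounded, the paraproduct decomposition gives $a_j\kappa-T_{a_j}\kappa\in C^\rho$. Hence $P\kappa\in C^{\rho-1}$, where $P=\sum_j\pl_jT_{a_j}$. Let $b=(a^*a)^{-1}a^*$. By the symbolic calculus for $C^\rho$ symbols (\cite[Sections 2 and 3]{Bon81}, \cite[Chapter 3]{Tay91}), $T_b$ gains one derivative in the Zygmund scale and $T_bP=1+R$, where $R$ gains $\min(\rho,1)$ derivatives. We have $R\kappa\in C^\rho$, using $\kappa\in L^\infty$ if $\rho<1$ and $\kappa\in C^{\rho-1}$ if $\rho>1$. Thus $\kappa=T_bP\kappa-R\kappa\in C^\rho$.
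\end{proof}

\subsection{Smoothness along the unstable leaves}

Let $\mu$ be the probability measure proportional to $\alpha\wedge(d\alpha)^n$, and set
\[ E_{u0}=E_u\oplus\R X,\qquad N=TM/E_{u0}.\]
We identify $N$ with $E_s$ when convenient, and $N^*$ with the annihilator of $E_{u0}$. The bundles $E_u$ and $E_s$ are Lagrangian in $\ker\alpha$. Hence $w\mapsto i_wd\alpha$ gives flow invariant isomorphisms
\begin{equation}\label{duality}
E_u\simeq E_{u0}/\R X\simeq N^*.
\end{equation}
We write $W^u(x)$ and $W^s(x)$ for the strong leaves. We shall use the following classical facts, see \cite{FH19}.
\begin{itemize}
\item[(A)] The strong and weak leaves are smooth, and their plaques vary continuously in the $C^\infty$ topology.
\item[(B)] The measure $\mu$ is ergodic, and every weak unstable leaf is dense.
\item[(C)] Weak stable holonomies between strong unstable plaques preserve Lebesgue null sets. A set of full $\mu$-measure has full Lebesgue measure in $W^u(x)$ for almost every $x$.
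\end{itemize}

For the rest of this section, assume that $E_u\in C^r$ for some real $r\geq 2$. A \emph{flow box} is a smooth chart $(v,u)\in\R^n\times\R^{n+1}$, with $u=(u_0,\dots,u_n)$, in which $X=\pl_{u_0}$ and $E_{u0}$ is transverse to the level sets of $u$. In a flow box, $E_{u0}$ is spanned by the commuting vector fields
\[ Y_0=X,\qquad Y_j=\pl_{u_j}+\sum_{i=1}^nq_{ij}\pl_{v_i},\quad 1\leq j\leq n.\]
The matrix $q$ is $C^r$ and does not depend on $u_0$. The weak unstable plaques are graphs $v=\Psi(z,u)$ with $\Psi(z,0)=z$. The map $\Xi(z,u)=(\Psi(z,u),u)$ is a $C^r$ diffeomorphism that sends $\pl_{u_j}$ to $Y_j$. In particular, weak unstable holonomies between smooth transversals are $C^r$.

\begin{defi}
For $0\leq\sigma\leq r$, let $\mc{C}^\sigma$ be the space of those $g\in C^{\sigma-}$ such that $\pl_u^\beta(g\circ\Xi)\in C^{\sigma-}$ for all $\beta$. Equivalently, $Y^\beta g\in C^{\sigma-}$ for all $\beta$.
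\end{defi}

\begin{lemm}\label{leafwise}
1) One has $\mc{C}^\sigma\cdot\mc{C}^{\sigma'}\subset\mc{C}^\sigma$ if $\sigma\leq\sigma'$ and $\sigma'>0$. If $\sigma>0$, smooth functions of elements of $\mc{C}^\sigma$ belong to $\mc{C}^\sigma$.\\
2) The coordinates $v,u$ and the matrix $q$ belong to $\mc{C}^r$. The coordinate derivatives of the flow box map $\mc{C}^\sigma$ to $\mc{C}^{\sigma-1}$ for $\sigma\geq 1$.\\
3) The spaces $\mc{C}^\sigma$ do not depend on the flow box.
\end{lemm}

\begin{proof}
Part 1) follows from \eqref{product} and the Leibniz and chain rules in the chart $\Xi$. By (A) and Lemma \ref{interp}, $\pl_u^\beta\Psi\in C^{r-}$ for all $\beta$. Since $q_{ij}\circ\Xi=\pl_{u_j}\Psi_i$, we get $v,q\in\mc{C}^r$. In the chart $\Xi$, the fields $\pl_{v_i}$ are combinations of the $\pl_{z_l}$ whose coefficients are entries of $(\pl_z\Psi)^{-1}$, and these lie in $\mc{C}^{r-1}$. The other coordinate fields of the flow box are $X$ and $Y_j-\sum_iq_{ij}\pl_{v_i}$. This proves 2). The fields $Y_j$ of a second flow box are combinations of those of the first, with coefficients that are smooth functions of $(v,u,q)$. So 3) follows from 1) and 2).
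\end{proof}

A section of a tensor bundle built from $N$ is said to be in $\mc{C}^\sigma$ if its components in the frame $[\pl_{v_i}]$ are. The transition matrices between these frames belong to $\mc{C}^r$. So does the matrix of \eqref{duality}, when $E_{u0}/\R X$ is given the frame $Y_1,\dots,Y_n$.

\subsection{Affine coordinates on the unstable leaves}

The \emph{Bott connection} $\nabla$ differentiates sections of $N$ along $E_{u0}$. Its parallel transport is the differential of the weak unstable holonomy, so the sections $dz_i$ of $N^*$ are parallel. In a flow box,
\[ \nabla_X[\pl_{v_l}]=0,\qquad \nabla_{Y_j}[\pl_{v_l}]=-\sum_i(\pl_{v_l}q_{ij})[\pl_{v_i}].\]
Thus $\nabla$ has coefficients in $\mc{C}^{r-1}$, and it preserves sections of class $\mc{C}^\sigma$ for $0\leq\sigma\leq r-1$. It is flow invariant. We extend it to tensors, and to $E_u$ by \eqref{duality}.

\begin{lemm}\label{affine}
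Let $x\in M$, and let $\iota:B\to W^s(x)$ be a smooth local parametrization by a small ball of $\R^n$, with $\iota(0)=x$. There is a local diffeomorphism $\Theta:B\times\R^n\times\R\to M$ of class $C^{r-1}$ with the following properties.\\
1) $\Theta(z,0,0)=\iota(z)$ and $\Theta(z,p,t)=\varphi_t(\Theta(z,p,0))$.\\
2) For each $z$, the map $\Theta(z,\cdot,0)$ is a smooth diffeomorphism from $\R^n$ onto $W^u(\iota(z))$.\\
3) In the local coordinates $(z,p,t)$ on $M$ given by $\Theta$, the frames $dz_i$ of $N^*$ and $\pl_{p_i}$ of $E_u$ are parallel and of class $C^{r-1}$.
\end{lemm}

\begin{proof}
Let $z_1,\dots,z_n$ be the transverse coordinates of a chart $\Xi$, and define sections $U_j$ of $E_u$ by $i_{U_j}d\alpha=dz_j$. They are parallel, $C^{r-1}$, and smooth on each leaf. They commute, because $\alpha([U_j,U_l])=-d\alpha(U_j,U_l)=0$ and
\[ i_{[U_j,U_l]}d\alpha=\mc{L}_{U_j}dz_l-i_{U_l}\mc{L}_{U_j}d\alpha=d(U_jz_l)-i_{U_l}d(dz_j)=0.\]
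Near the origin, the exponential map $\exp_y:E_u(y)\to W^u(y)$ of $\nabla$ is therefore
\[ \exp_y\Big(\sum_jp_jU_j(y)\Big)=e^{p_1U_1}\circ\dots\circ e^{p_nU_n}(y).\]
It is $C^{r-1}$ in $(y,p)$ and sends constant fields to parallel fields. It maps a ball of uniform radius smoothly and diffeomorphically onto a neighborhood of $y$ of uniform size in $W^u(y)$. Now $\exp_y=\varphi_t\circ\exp_{\varphi_{-t}y}\circ\, d\varphi_{-t}$. Taking $t$ large, we see that $\exp$ is defined and $C^{r-1}$ on all of $E_u$. We also see that each $\exp_y$ is a smooth diffeomorphism onto $W^u(y)$ which sends constant fields to parallel fields.

Choose the $z_j$ near $x$ so that they extend $\iota^{-1}$, and set
\[ \Theta(z,p,t)=\varphi_t\Big(\exp_{\iota(z)}\sum_jp_jU_j(\iota(z))\Big).\]
Continuing the $z_j$ along the leaves gives, near the image of any point, a $C^r$ submersion $\zeta$ that is constant on plaques and satisfies $\zeta\circ\Theta=z$. Hence $d\Theta$ is invertible. Moreover $\pl_{p_j}$ corresponds to $d\zeta_j$ under \eqref{duality}, since both are parallel and they correspond at $\iota(z)$. This gives 3).
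\end{proof}

\section{The fast stable directions}

In this section we assume that $E_u\in C^2$.

\subsection{Smoothness along fast fields}

\begin{defi}\label{fast}
A \emph{fast field} is a smooth nowhere vanishing vector field $V$ on an open subset $O$ of a strong stable leaf, tangent to that leaf, such that:\\
a) for every $y\in O$,
\[ \liminf_{t\to+\infty}\,e^{-\nu t}\,\|(d\varphi_t|_{E_s(y)})^{-1}\|\,|d\varphi_tV(y)|=0;\]
b) the restriction of $E_u$ to $O$ has continuous derivatives of all orders along $V$.
\end{defi}

The flow sends fast fields to fast fields. To construct them, fix a small closed ball $B\subset\R^n$ centered at $0$. Let $\iota_y:B\to W^s(y)$ be the Riemannian exponential map of the leaf, written in an orthonormal frame of $E_s(y)$ that depends measurably on $y$. Let $f=\varphi_T$, with $T$ so large that the maps $f_y=\iota_{fy}^{-1}\circ f\circ\iota_y:B\to B$ are defined and satisfy $\|df_y\|\leq 1/2$. By (A), the maps $f_y$ and the matrices $(df_y)^{-1}$ are bounded in $C^\infty(B)$, uniformly in $y$. Set
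\[ \Phi_{k,y}=f_{f^{k-1}y}\circ\dots\circ f_y,\qquad \Pi_{k,y}(z)=(d\Phi_{k,y}(z))^{-1},\qquad m_k(y)=\|\Pi_{k,y}(0)\|.\]
Note that $m_0=1$, $m_{k+1}(y)\geq 2m_k(y)$ and $m_{k+1}(y)\geq 2m_k(fy)$. We also have
\begin{equation}\label{contraction}
\|\Phi_{k,y}\|_{C^l(B)}\leq C_l2^{-k}\qquad\text{for all }l.
\end{equation}
Indeed, this is clear for $l\leq1$. For $l\geq 2$, the chain rule and induction on $l$ give $\|d^l\Phi_{k+1,y}\|\leq\frac12\|d^l\Phi_{k,y}\|+C_l4^{-k}$.

The next lemma is close to Ruelle's perturbation theorem for matrix products \cite{Rue79}. Since we work at the critical exponent, it matters that the loss in it depends on $j$ and not on $k$.

\begin{lemm}\label{distortion}
For $\mu$-almost every $y$, every $\eps>0$ and every $l$, there is $C$ such that for all $0\leq j\leq k$,
\begin{align}
m_j(y)\,m_{k-j}(f^jy)&\leq Ce^{\eps j}m_k(y),\label{dist1}\\
\|\Pi_{k-j,f^jy}\|_{C^l(B)}&\leq Ce^{\eps j}m_{k-j}(f^jy).\label{dist2}
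\end{align}
\end{lemm}

\begin{proof}
We first note that if $R\geq 1$ is measurable and finite almost everywhere, then
\begin{equation}\label{tempered}
R\leq C\,R\circ f\quad\Longrightarrow\quad \log R(f^jy)=o(j)\ \text{ for almost every }y.
\end{equation}
Indeed, $\log R\circ f-\log R$ is bounded below. By Birkhoff's theorem, $j^{-1}\log R\circ f^j$ converges almost everywhere in $(-\infty,+\infty]$. It also converges to $0$ in measure.

The matrices $A_k(y)=\Pi_{k,y}(0)^\top$ form a cocycle over $f$, with $A_1^{\pm1}$ bounded and $\|A_k\|=m_k$. Let $E_1(y)$ be the Oseledets space of its top exponent $\lambda(y)$. Since the other exponents are smaller, the function
\[ R(y)=\sup_{k\geq0}\frac{\|A_k(y)\|}{\|A_k(y)|_{E_1(y)}\|}\]
is finite almost everywhere. It satisfies $R\leq C\,R\circ f$. Both $m_j(y)$ and the smallest singular value of $A_j(y)|_{E_1(y)}$ are of the form $e^{\lambda(y)j+o(j)}$. Therefore
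\[ m_k(y)\geq\|A_{k-j}(f^jy)|_{E_1(f^jy)}\|\,e^{\lambda(y)j+o(j)}\geq\frac{m_{k-j}(f^jy)}{R(f^jy)}\,m_j(y)\,e^{o(j)},\]
where the terms $o(j)$ do not depend on $k$. With \eqref{tempered}, this proves \eqref{dist1}.

Next write $\Pi_{k,y}=c_0c_1\cdots c_{k-1}$, where $c_j=(df_{f^jy})^{-1}\circ\Phi_{j,y}$. By \eqref{contraction}, $\|c_j-c_j(0)\|_{C^l}\leq C_l2^{-j}$. Telescoping the product gives
\[ \Pi_{k,y}=\Pi_{k,y}(0)+\sum_{j<k}\Pi_{j,y}\,\big(c_j-c_j(0)\big)\,\Pi_{k-j-1,f^{j+1}y}(0).\]
Put $b_k=\|\Pi_{k,y}\|_{C^l}/m_k(y)$. Using $m_j\leq m_{j+1}$ and \eqref{dist1} with $e^\eps=3/2$, we obtain
\[ b_k\leq C+C\sum_{j<k}(3/4)^jb_j.\]
By Gronwall's lemma, $R_l(y):=\sup_kb_k$ is finite almost everywhere. Since $\Pi_{k,y}=c_0\cdot(\Pi_{k-1,fy}\circ f_y)$ and $m_k(y)\geq m_{k-1}(fy)$, we have $R_l\leq C_l\,R_l\circ f$. Now \eqref{tempered} gives \eqref{dist2}.
\end{proof}

\begin{prop}\label{fastexist}
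Almost every point of $M$ lies in the domain of a fast field.
\end{prop}

\begin{proof}
Complete the frame $d\iota_y(\pl_{z_i})$ of $E_s$ to a symplectic frame of $\ker\alpha$ along $\iota_y(B)$. We do this by adding the dual frame of $JE_s$, where $J$ is a smooth complex structure on $\ker\alpha$ compatible with $d\alpha$. These frames are bounded in $C^\infty(B)$, uniformly in $y$. Since $df$ is symplectic and preserves $E_s$, its matrix is
\[ \begin{pmatrix}a&b\\0&a^{-\top}\end{pmatrix},\qquad a=df_y.\]
The bundle $E_u$ is a graph $\{(Q_yh,h):h\in\R^n\}$. As $E_u\in C^2(M)$, the matrices $Q_y$ are bounded in $C^2(B)$, and their second derivatives have a modulus of continuity independent of $y$. The invariance of $E_u$ reads
\[ Q_y=a^{-1}(Q_{fy}\circ f_y)a^{-\top}-a^{-1}b.\]
We regard $Q_y$ as a contravariant $2$-tensor on $B$. The equation then becomes $Q_y=f_y^*Q_{fy}+\psi_y$, where $\psi_y=-a^{-1}b$ is uniformly bounded in $C^\infty(B)$.

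Fix $y$ as in Lemma \ref{distortion}, and write $\Phi_k=\Phi_{k,y}$, $m_k=m_k(y)$, $Q_k=Q_{f^ky}$ and $\psi_k=\psi_{f^ky}$. Iterating the equation gives
\begin{equation}\label{iterated}
Q_0=\Phi_k^*Q_k+\sum_{j<k}\Phi_j^*\psi_j.
\end{equation}
Choose a unit vector $w_k\in\R^n$ with $|\Pi_{k,y}(0)w_k|=m_k$, and define vector fields on $B$ by
\[ V_{k,j}=m_k^{-1}\,\Pi_{k-j,f^jy}\,w_k,\qquad V_k=V_{k,0}.\]
Then $V_k=\Phi_j^*V_{k,j}$ for $0\leq j\leq k$, and $|V_k(0)|=1$. Lemma \ref{distortion} and \eqref{contraction} give, for every $\eps>0$, every $l$ and every smooth contravariant $2$-tensor $S$,
\begin{equation}\label{Vbounds}
\|V_{k,j}\|_{C^l}\leq Ce^{\eps j}m_j^{-1},\qquad \|\Phi_j^*S\|_{C^l}\leq Cm_j^2\|S\|_{C^l},
\end{equation}
with $C$ independent of $j,k$. Along a subsequence, $V_k$ converges in $C^\infty(B)$ to a field $V$ with $|V(0)|=1$.

We apply $\mc{L}_{V_k}^3$ to \eqref{iterated}. By \eqref{Vbounds},
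\[ \|\mc{L}_{V_k}^3\Phi_j^*\psi_j\|_{C^l}=\|\Phi_j^*\mc{L}_{V_{k,j}}^3\psi_j\|_{C^l}\leq Ce^{3\eps j}m_j^{-1}\leq Ce^{3\eps j}2^{-j}.\]
So the contribution of the sum in \eqref{iterated} is bounded in $C^\infty(B)$, uniformly in $k$. For the first term, $V_{k,k}=w_k/m_k$ is a constant field, and hence
\[ \mc{L}_{V_k}^2\Phi_k^*Q_k=m_k^{-2}\Phi_k^*(\pl_{w_k}^2Q_k)=m_k^{-2}\Phi_k^*S_k+o_{C^0}(1),\qquad S_k=\pl_{w_k}^2Q_k(0).\]
Here we used the bound $\|\Pi_{k,y}\|_{C^0}\leq Cm_k$, the equicontinuity of the second derivatives of the $Q_k$, and the fact that $\Phi_k(B)$ shrinks to $0$. The tensor $S_k$ is constant, so $\mc{L}_{V_k}\Phi_k^*S_k=0$. It follows that $\mc{L}_{V_k}^3\Phi_k^*Q_k\to0$ in the sense of distributions. Passing to the limit, we find that $\mc{L}_V^3Q_0$ is smooth in the interior of $B$.

In coordinates near $0$ in which $V=\pl_1$, the components of $Q_0$ are $C^2$ and their third $\pl_1$-derivatives are smooth. This proves b) for the field $(\iota_y)_*V$ near $y$. Finally, $d\Phi_j\,V=\lim_kV_{k,j}\circ\Phi_j$, so $\|\Pi_{j,y}\|\,|d\Phi_j\,V|\leq Ce^{\eps j}$ on $B$. Taking $\eps<\nu T$ proves a).
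\end{proof}

\subsection{Intermediate foliations}

By a $C^2$ foliation we mean one defined by local $C^2$ submersions. The next proposition is where the exactness of $d\alpha$ is essential.

\begin{prop}\label{nofoliation}
There is no $C^2$ foliation $\mc{F}$ of $M$ of codimension $\ell$, with $0<\ell<n$, such that $E_{u0}\subset T\mc{F}$.
\end{prop}

\begin{proof}
Suppose that $\mc{F}$ is defined by $C^2$ submersions $w_i:O_i\to\R^\ell$, where $(O_i)$ is a finite cover of $M$. Let $(\chi_i)$ be a subordinate smooth partition of unity, and set
\[ \tau_i=dw_i^1\wedge\dots\wedge dw_i^\ell,\qquad g_i=\log|\tau_i|\in C^1(O_i),\qquad \theta=\sum_i\chi_i\,dg_i,\qquad \eta=\sum_id\chi_i\wedge dg_i.\]
The forms $\theta$ and $\eta$ are continuous. Approximating the $g_i$ in $C^1$, we obtain smooth forms $\theta_\eps$ with $\theta_\eps\to\theta$ and $d\theta_\eps\to\eta$ uniformly. This justifies the uses of Stokes' formula below.

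The function $g_i-g_j$ is the logarithm of the Jacobian of a transition map, so it is locally constant along the leaves. Consequently $\theta=dg_j$ on $T\mc{F}|_{O_j}$. Also, $\eta=\sum_id\chi_i\wedge d(g_i-g_j)$ on $O_j$, so $\eta$ lies in the ideal generated by the annihilator $(T\mc{F})^\perp$. This gives Bott's vanishing $\eta^{\ell+1}=0$. In particular,
\begin{equation}\label{bott}
\eta^n=0.
\end{equation}

The flow preserves $\mc{F}$, since $X$ is tangent to it. Define
\[ J_t(x)=\log\frac{|(\varphi_t)_*\tau|}{|\tau|},\qquad 0\neq\tau\in\Lambda^\ell(T_x\mc{F})^\perp.\]
Taking $\tau=\tau_i(x)$ shows that $J_t\in C^1(M)$. The form $(\varphi_t)_*\tau_i$ is associated with the submersion $w_i\circ\varphi_{-t}$, which also defines $\mc{F}$. Hence $\log|(\varphi_t)_*\tau_i|$ is a local primitive of $\theta$ along the leaves. Moreover $(\varphi_t)_*\tau_i=\tau_i$ locally for small $t$. These two facts give
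\begin{equation}\label{modular}
\varphi_t^*\theta-\theta=dJ_t\ \text{ on }T\mc{F},\qquad J_t=\int_0^t\theta(X)\circ\varphi_{t'}\,dt'.
\end{equation}
The flow expands $(T\mc{F})^\perp\subset N^*$, so $c:=\int\theta(X)\,d\mu\geq\ell\nu>0$.

For $0\leq k\leq n$, define a continuous vector field $X_k$ by
\[ \xi\wedge\eta^k\wedge(d\alpha)^{n-k}=\xi(X_k)\,\alpha\wedge(d\alpha)^n\qquad\text{for all }\xi\in T^*M.\]
Both $\eta$ and $d\alpha$ lie in the ideal generated by $N^*$, which has rank $n$. The left hand side thus vanishes for $\xi\in N^*$, and $X_k$ is a section of $E_{u0}$. Stokes' formula gives
\[ \int X_kh\,d\mu=0\quad\text{for }h\in C^1(M),\qquad \int\alpha(X_{k+1})\,d\mu=\int\theta(X_k)\,d\mu\quad\text{for }k<n.\]
The second identity comes from $d(\alpha\wedge\theta)=d\alpha\wedge\theta-\alpha\wedge\eta$. The first identity, together with \eqref{modular} and \eqref{anosov}, shows that for $t\geq0$,
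\[ \int\theta(X_k)\,d\mu=\int(\varphi_{-t}^*\theta)(X_k)\,d\mu=\int\alpha(X_k)\,\big(\theta(X)\circ\varphi_{-t}\big)\,d\mu+\mc{O}(e^{-\nu t}).\]
Averaging in $t$ and using ergodicity, we get $\int\alpha(X_{k+1})\,d\mu=c\int\alpha(X_k)\,d\mu$. Since $X_0=X$, it follows that $\int\alpha(X_n)\,d\mu=c^n>0$. This contradicts \eqref{bott}.
\end{proof}

\subsection{Transport of the fast fields}

For $\xi\in N_x^*$ and $y\in W^u(x)$, let $\xi_y\in N_y^*$ be the parallel transport of $\xi$ in the simply connected leaf $W^u(x)$. Below, \emph{non-null} means of positive outer Lebesgue measure in the leaf, so that no measurability is required.

\begin{prop}\label{spanning}
Let $x\in M$ and $\xi\in N_x^*\setminus\{0\}$. The set of $y\in W^u(x)$ such that $\xi_y(V(y))\neq0$ for some fast field $V$ defined near $y$ is non-null.
\end{prop}

\begin{proof}
Let $G_y\subset N_y$ be the span of the values at $y$ of all fast fields, with $G_y=0$ if there are none. Define the linear subspace
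\[ Z_x=\{\xi\in N_x^*\ :\ \xi_y|_{G_y}=0\text{ for almost every }y\in W^u(x)\}.\]
We must show that $Z_x=0$. The family $Z$ is parallel along strong unstable leaves and flow invariant. Hence it is parallel along weak unstable leaves.

\emph{Step 1: $Z$ is a continuous subbundle.} We first show that $Z$ is closed in $N^*$. Let $\xi\in N_x^*\setminus Z_x$. By countable subadditivity, there are $\delta>0$ and a bounded non-null set $A\subset W^u(x)$ with the following property. For each $y\in A$, there is a fast field $V_y$ on the $\delta$-ball of $W^s(y)$ around $y$ such that
\[ \|V_y\|_{C^1}\leq1,\qquad |\xi_y(V_y(y))|\geq\delta.\]
If $x'$ is close to $x$, the local weak stable holonomy $h$ maps a fixed compact disk containing $A$ into $W^u(x')$. Write $h(y)=\varphi_{t(y)}(y')$ with $y'\in W^s_{\loc}(y)$. As $(x',\xi')\to(x,\xi)$ in $N^*$, we have $t(y)\to0$, $y'\to y$ and $\xi'_{h(y)}\to\xi_y$, uniformly on this disk. So for $(x',\xi')$ close to $(x,\xi)$ and all $y\in A$, the covector $\xi'_{h(y)}$ does not vanish on the fast field $(\varphi_{t(y)})_*V_y$. By (C), $h(A)$ is non-null. Thus $\xi'\notin Z_{x'}$.

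It follows that each set $\{x:\dim Z_x\geq k\}$ is closed. It is a union of weak unstable leaves, so by (B) it is empty or equal to $M$. Therefore $Z$ is closed and has constant rank, and so it is a continuous subbundle. Let $F\subset N\simeq E_s$ be its annihilator, and let $m$ be the rank of $F$. Applying the definition of $Z$ to a basis of $Z_x$, we see that for every $x$,
\begin{equation}\label{GinF}
G_y\subset F_y\quad\text{for almost every }y\in W^u(x).
\end{equation}
By Proposition \ref{fastexist} and (C), we have $m\geq1$.

\emph{Step 2: $F$ is spanned by holonomy images of fast fields.} Let $(x_j)$ be a dense sequence in $M$. Let $\mc{B}$ be the union of the weak stable leaves through those points $y\in\bigcup_jW^u(x_j)$ at which $G_y\not\subset F_y$. By \eqref{GinF} and (C), $\mc{B}$ meets every strong unstable leaf in a null set.

Let $V$ be a fast field on a leaf disjoint from $\mc{B}$. Extend it locally by the flow to an open subset of the weak stable leaf. By the local product structure, $\bigcup_jW^u(x_j)$ meets this open set in a dense subset. At these points the extended field belongs to $F$. By continuity, $V$ is a section of $F$.

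Fix $x\in M$. The parallel transports to $x$ of the spaces $G_y$, for $y\in W^u(x)\setminus\mc{B}$, lie in $F_x$. They span $F_x$, because a covector that annihilates them belongs to $Z_x$. Choose fast fields $V_1,\dots,V_m$, defined near points $y_1,\dots,y_m\in W^u(x)\setminus\mc{B}$, whose values give a basis of $F_x$. Let $\tilde V_i$ be the pull-back of $V_i$ by the weak unstable holonomy $W^s_{\loc}(x)\to W^s_{\loc}(y_i)$. This holonomy is $C^2$ and preserves $F$. Hence $\tilde V_1,\dots,\tilde V_m$ is a $C^1$ frame of $F$ on $W^s_{\loc}(x)$ near $x$, and the local flows of the $\tilde V_i$ are $C^2$.

\emph{Step 3: $F\oplus E_{u0}$ is tangent to a $C^2$ foliation.} Near $x$, the bundle $\hat F=F\oplus E_{u0}$ is the pull-back of $F|_{W^s_{\loc}(x)}$ by the $C^2$ projection along weak unstable plaques. So $\hat F$ is $C^1$ on $M$. Its Frobenius tensor
\[ \Lambda:\hat F\times\hat F\to TM/\hat F,\qquad \Lambda(w,w')=[w,w']\bmod\hat F,\]
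is continuous and flow invariant. Locally it is the pull-back of the Frobenius tensor of $F$ on a transversal, so it is also invariant under weak unstable holonomy. Since $TM/\hat F$ is a quotient of $E_s$, flow invariance gives, for $w\in F_{y_i}$ and $t\geq0$,
\[ |\Lambda(V_i(y_i),w)|\leq C\,\|(d\varphi_t|_{E_s(y_i)})^{-1}\|\,|d\varphi_tV_i(y_i)|\,e^{-\nu t}|w|.\]
By Definition \ref{fast} a), the left hand side is zero. Transporting to $x$, we get $\Lambda_x=0$. As $x$ is arbitrary, $\hat F$ is integrable.

Let $\Sigma\subset W^s_{\loc}(x)$ be a smooth $(n-m)$-dimensional disk through $x$, transverse to $F$. The map
\[ (t_1,\dots,t_m,w)\mapsto e^{t_1\tilde V_1}\circ\dots\circ e^{t_m\tilde V_m}(w),\qquad w\in\Sigma,\]
is a $C^2$ chart of $W^s_{\loc}(x)$ near $x$, in which the plaques of $F$ are the level sets of $w$. Composing $w$ with the projection along weak unstable plaques, we obtain a $C^2$ submersion with kernel $\hat F$. Thus $\hat F$ is tangent to a $C^2$ foliation of codimension $n-m<n$. Proposition \ref{nofoliation} forces $m=n$, that is, $Z=0$.
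\end{proof}

\section{Regularity and rigidity of the unstable bundle}

\subsection{The transverse Hessian}

Assume that $E_u\in C^r$ for some real $r\geq2$. Using \eqref{duality}, consider the bundle
\[ \mc{E}=N^*\otimes N^*\otimes\Hom(E_{u0}/\R X,N)\simeq N^*\otimes N^*\otimes N\otimes N.\]
Each flow box defines a local section $K_{\loc}$ of $\mc{E}$, of class $C^{r-2}\cap\mc{C}^{r-2}$, by
\[ K_{\loc}([\pl_{v_a}],[\pl_{v_b}])\,Y_j=\sum_i(\pl_{v_a}\pl_{v_b}q_{ij})\,[\pl_{v_i}].\]
We keep the notation $f=\varphi_T$.

\begin{lemm}\label{hessian}
There is a global section $K$ of $\mc{E}$, of class $C^{r-2}\cap\mc{C}^{r-2}$, such that $K-K_{\loc}\in\mc{C}^{r-1}$ in every flow box. It satisfies
\begin{equation}\label{almostinv}
\nabla_XK\in\mc{C}^{r-1},\qquad K-f_*K\in\mc{C}^{r-1}.
\end{equation}
\end{lemm}

\begin{proof}
View $E_{u0}/\R X$ as a section of the smooth bundle of $n$-planes in $TM/\R X$. In a flow box, $q$ is the fiber coordinate of this section. The vertical tangent space along the section is $\Hom(E_{u0}/\R X,N)$, and a variation $\dot q$ corresponds to the map $Y_j\mapsto\sum_i\dot q_{ij}[\pl_{v_i}]$. The full coordinate Hessian of $q$ is thus a symmetric bilinear form $H$ on $TM$ with values in this space.

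In a second flow box, the fiber coordinate is a smooth function of $(v,u,q)$. Differentiating this relation twice, we see that the two forms $H$ differ by a smooth function of $(v,u,q,\pl q)$. By Lemma \ref{leafwise}, this difference lies in $\mc{C}^{r-1}$. Moreover, $H(Y_j,\pl)=Y_j(\pl q)\in\mc{C}^{r-1}$ for every coordinate field $\pl$.

The section $K_{\loc}$ is obtained from $H$ by lifting $N$ to the span of the $\pl_{v_i}$. The lifts given by two flow boxes differ by combinations of the $Y_j$ with coefficients in $\mc{C}^r$. Hence the two sections $K_{\loc}$ differ by an element of $\mc{C}^{r-1}$, and a partition of unity gives $K$. Finally, \eqref{almostinv} holds because $\nabla_XK_{\loc}=0$ and $f$ sends flow boxes to flow boxes.
\end{proof}

Fix $x\in M$ and take $\Theta$ as in Lemma \ref{affine}. The $dz_i$ induce a parallel frame of $\mc{E}$. Let $\hat K(z,p,t)$ be any one component of $K\circ\Theta$ in this frame.

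\begin{prop}\label{polynomial}
Let $\rho\in(r-2,r-1)$ be a non-integer. There are an integer $L$ and functions $\kappa_\beta\in C^{r-2}$ and $\mc{R}\in C^\rho$ such that
\[ \hat K(z,p,t)=\sum_{|\beta|<L}\kappa_\beta(z)\,p^\beta+\mc{R}(z,p,t)\qquad\text{on }B\times\R^n\times\R.\]
\end{prop}

\begin{proof}
Let $\nabla^u$ be the restriction of $\nabla$ to directions in $E_u$. By \eqref{duality}, the dual bundle of $E_u$ is $N$. So $K_L=(\nabla^u)^LK$ is a section of $N^{\otimes L}\otimes\mc{E}$, of class $\mc{C}^{r-2}\subset C^{-1/2}$. Since $\nabla^u$ commutes with $f_*$, \eqref{almostinv} gives
\begin{equation}\label{cohom}
K_L-f_*K_L\in\mc{C}^{r-1}\subset C^\rho.
\end{equation}

We claim that there is $C_0$, independent of $L$, such that on sections of $N^{\otimes L}\otimes\mc{E}$,
\begin{equation}\label{transfer}
\|f_*^k\|_{C^\sigma\to C^\sigma}\leq C_Le^{(C_0-L\nu T)k},\qquad \sigma\in\{-\tfrac12,\rho\},\quad k\geq0.
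\end{equation}
To see this, realize $N$ and $\mc{E}$ as $C^r$ subbundles of trivial bundles. Then $f_*^kS=(A_k^{\otimes L}\otimes B_k)\,(S\circ f^{-k})$. Here $A_k$ and $B_k$ are the $C^r$ matrices that give the action of $df^k$ on $N$ and on $\mc{E}$, extended by zero on the orthogonal complements. The $C^r$ norms of $A_k$ and $B_k$, and the norm of $S\mapsto S\circ f^{-k}$ on $C^\sigma$, grow at most exponentially, at rates that do not depend on $L$. On the other hand,
\[ \|A_k^{\otimes L}\|_{C^r}\leq C_L\|A_k\|_{C^0}^{L-1}\|A_k\|_{C^r},\qquad \|A_k\|_{C^0}\leq Ce^{-\nu Tk},\]
by the tame product estimate and \eqref{anosov}. Together with \eqref{product}, this proves \eqref{transfer}.

Choose $L\geq 1$ with $L\nu T>C_0$. Then $f_*^kK_L\to0$ in $C^{-1/2}$, and so
\[ K_L=\sum_{k\geq0}f_*^k(K_L-f_*K_L).\]
By \eqref{cohom} and \eqref{transfer}, the series converges in $C^\rho$. Hence $K_L\in C^\rho$.

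We now restrict to the leaves. In a chart $\Xi$, the operator $(\nabla^u)^L$ has the form $S\mapsto\sum_\gamma\pl_u^\gamma(c_\gamma S)$, with $c_\gamma\in\mc{C}^{r-1}$. The sections $K$ and $K_L$ are continuous. Testing against products $\psi_1(z)\psi_2(u)$ therefore shows that $(\nabla^u)^LK=K_L$ holds in the sense of distributions on \emph{every} weak unstable plaque. On such a plaque, $(p,t)$ are smooth coordinates, and both our frame and the fields $\pl_{p_i}$ are parallel. So for fixed $z$ and $|\beta|=L$, the distribution $\pl_p^\beta\hat K$ is a component of $K_L\circ\Theta$. By continuity in $t$, the same holds for fixed $z$ and $t$.

It follows that $\hat K(z,\cdot,0)$ is $C^L$, and that its derivatives of order $L$ are $C^\rho$ functions of $(z,p)$. Taylor's formula gives
\[ \hat K(z,p,t)=\sum_{|\beta|<L}\kappa_\beta(z)p^\beta+\sum_{|\beta|=L}\frac{Lp^\beta}{\beta!}\int_0^1(1-\tau)^{L-1}(\pl_p^\beta\hat K)(z,\tau p,0)\,d\tau+\int_0^t\pl_t\hat K(z,p,t')\,dt'.\]
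The function $\pl_t\hat K$ is a component of $(\nabla_XK)\circ\Theta$, so it is $C^\rho$ by \eqref{almostinv}. The last two terms thus add up to a function $\mc{R}\in C^\rho$. Finally, each $\kappa_\beta$ is a linear combination of the functions $(\hat K-\mc{R})(\cdot,p,0)$ for finitely many values of $p$. Hence $\kappa_\beta\in C^{r-2}$.
\end{proof}

\subsection{The elliptic system and the rigidity theorem}

\begin{prop}\label{gain}
If $E_u\in C^r$ for some real $r\geq2$, then $E_u\in C^{(r+1)-}$.
\end{prop}

\begin{proof}
Fix $x\in M$ and a non-integer $\rho\in(r-2,r-1)$. We use the notation of Proposition \ref{polynomial} and write $\kappa=(\kappa_\beta)_{|\beta|<L}$.

Let $y\in W^u(x)$, and let $V$ be a fast field defined near $y$. Choose a flow box at $y$ in which $W^s_{\loc}(y)=\{u=0\}$ and $V=\pl_{v_1}$ on this set. By Definition \ref{fast} b) and Lemma \ref{interp}, $\pl_{v_1}q(\cdot,0)\in C^{r-}$. So $V$ maps the components of $K_{\loc}|_{W^s_{\loc}(y)}$ into $C^{(r-2)-}\subset C^{\rho-1}$. The same is true for $K$, because $K-K_{\loc}\in C^\rho$. By the Leibniz rule and \eqref{product}, it remains true in any $C^{r-1}$ frame, and in particular in the parallel frame.

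The weak unstable holonomy from $W^s_{\loc}(x)$ to $W^s_{\loc}(y)$ is a $C^r$ diffeomorphism. Near $z=0$ it has the form
\[ h(z)=\Theta(z,p_y(z),t_y(z)),\qquad p_y,t_y\in C^{r-1},\qquad y=\Theta(0,p_y(0),0).\]
Let $\tilde V=h^*V\in C^{r-1}$ and $\hat K_y(z)=\hat K(z,p_y(z),t_y(z))\in C^{r-2}$. We have just shown that $\tilde V\hat K_y\in C^{\rho-1}$. Hence $\dive(\hat K_y\tilde V)=\tilde V\hat K_y+\hat K_y\dive\tilde V\in C^{\rho-1}$. The contribution of $\mc{R}$ to this divergence is also in $C^{\rho-1}$. We conclude that
\begin{equation}\label{system}
\sum_{j=1}^n\pl_{z_j}\Big(\tilde V^j(z)\sum_{|\beta|<L}p_y(z)^\beta\,\kappa_\beta(z)\Big)\in C^{\rho-1}\quad\text{near }z=0.
\end{equation}

Each pair $(y,V)$ gives one such equation for $\kappa$, with coefficients in $C^{r-1}\subset C^\rho$. Let $\xi\in\R^n\simeq N_x^*$, and identify a real vector $(c_\beta)_{|\beta|<L}$ with the polynomial $P(p)=\sum_\beta c_\beta p^\beta$. Up to a factor $i$, the symbol of \eqref{system} at $(0,\xi)$, applied to this vector, is
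\begin{equation}\label{symbol}
\xi_y(V(y))\,P(p_y(0)).
\end{equation}
Suppose that $\xi\neq0$ and $P\neq0$. The map $y\mapsto p_y(0)$ is a diffeomorphism from $W^u(x)$ onto $\R^n$, so $P(p_y(0))$ vanishes only on a null set of $y$. By Proposition \ref{spanning}, there is a pair $(y,V)$ for which \eqref{symbol} is nonzero. This is an open condition on $(\xi,P)$, and the set $\{|\xi|=\|P\|=1\}$ is compact. Therefore finitely many of the equations \eqref{system} form a system whose symbol at $z=0$ is injective for all $\xi\neq0$.

Since $\kappa\in C^{r-2}\subset C^0\cap C^{\rho-1}$, Lemma \ref{elliptic} shows that $\kappa\in C^\rho$ near $0$. This applies to every component $\hat K$, so $K\in C^\rho$ near $x$. By Lemma \ref{hessian}, $\pl_v^2q\in C^\rho$ in a small flow box at $x$. For every coordinate field $\pl$ and $1\leq j\leq n$ we have
\[ \pl_{u_j}\pl q=Y_j(\pl q)-\sum_iq_{ij}\,\pl_{v_i}\pl q,\qquad Y_j(\pl q)\in\mc{C}^{r-1}\subset C^\rho.\]
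Apply this first with $\pl=\pl_{v_l}$ and then with $\pl=\pl_{u_l}$. We find that all second derivatives of $q$ are $C^\rho$. Thus $E_{u0}$, and with it $E_u=E_{u0}\cap\ker\alpha$, is $C^{2+\rho}$ near $x$. Since $x$ and $\rho$ are arbitrary, the result follows.
\end{proof}

\begin{theo}\label{main}
Let $\varphi_t$ be a smooth contact Anosov flow on a closed connected manifold $M$ of dimension $2n+1$, with $n\geq1$.\\
1) If $E_u$ is of class $C^2$, then $E_u$ is of class $C^\infty$. The same holds for $E_s$.\\
2) If $E_u\in H^s$ for some $s>n+\frac52$, then $E_u$ is of class $C^\infty$.\\
3) If $E_u$ and $E_s$ are both of class $C^2$, then, up to finite covers and a smooth time change, $\varphi_t$ is smoothly conjugate to the geodesic flow of a compact locally symmetric space of negative curvature.
\end{theo}

\begin{proof}
Starting from $r=2$, Proposition \ref{gain} shows by induction that $E_u\in C^{2+k/2}$ for all $k\geq0$. Replacing $\alpha$ by $-\alpha$ reverses the flow and gives the statement for $E_s$. This proves 1). Part 2) follows from 1), since $H^s(M)\subset C^2(M)$ for $s>2+\frac{2n+1}{2}$. In 3), both bundles are smooth by 1). For contact Anosov flows with smooth splitting, the conclusion of 3) is the theorem of Ghys \cite{Ghy87} when $n=1$, and of Benoist--Foulon--Labourie \cite{BFL92} when $n\geq2$.
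\end{proof}

\begin{rem}\label{sharp}
The exponent in 1) is optimal in every dimension. Given $\delta>0$, the geodesic flow of a metric close enough to a real hyperbolic one has $C^{2-\delta}$ bundles \cite{Has94}. The flip exchanges the two bundles, and by \cite{Ghy87,BFL92,BCG95} they are smooth only if the metric is locally symmetric.

The contact assumption is also needed, as de la Llave's skew products \cite{Lla92} show. Let $A,B\in{\rm SL}_2(\mathbb{Z})$ have eigenvalues $a^{\pm1}$ and $b^{\pm1}$, with $a,b>1$. Let $e_A$ be an unstable eigenvector of $A$, let $e_B$ be a stable eigenvector of $B$, and let $\psi(x)=\eps\cos(2\pi x_1)$ with $\eps>0$ small. The map $(x,y)\mapsto(Ax,By+\psi(x)e_B)$ is a volume preserving Anosov diffeomorphism of $\mathbb{T}^4$. Its unstable bundle is spanned by the unstable direction of $B$ and by $(e_A,g(x)e_B)$, where
\[ g(x)=\sum_{k\geq1}a^{-k}b^{1-k}(\pl_{e_A}\psi)(A^{-k}x).\]
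This lacunary series is in $C^r$ for $r<1+\log b/\log a$, and not for larger $r$ than $1+\log b/\log a$. Taking suspensions with $b$ large, we see that there is no threshold independent of the rates for general volume preserving Anosov flows in dimension $5$.
\end{rem}

\begin{rem}
We do not claim that the Sobolev exponent in 2) is optimal. It improves on \eqref{oldthreshold} when $2\nu_u^{\max}/\nu_u^{\min}>n+\frac52$. For $n=1$, any $s>2$ is enough by \cite[Theorem 1]{GdP21}. We do not know whether this holds for $n\geq2$, since our proof needs $C^2$ holonomies. We also do not know whether smoothness of $E_u$ forces smoothness of $E_s$ when $n\geq 2$.
\end{rem}

\end{document}
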